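\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Liouville type theorems on convex domains]{Liouville type theorems for the $p$-Laplacian with a nonlinear boundary condition on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of the Sobolev trace equation on an arbitrary convex cone, for all $1<p<n$ and with no assumption on energy or growth. A critical term in the interior is allowed, and the subcritical equations are shown to have no positive solution. This extends the half-space theorem of Escobar, Li-Zhu, Chipot-Shafrir-Fila and Ou to wedges, corners and general convex cones. We also prove a uniqueness theorem on bounded convex domains. As a consequence, every positive critical point of the sharp trace inequality on a convex cone is an extremal.
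\end{abstract}
\maketitle

\section{Introduction}

The study of the Yamabe problem on manifolds with boundary relies on the following classification. It was found by Escobar \cite{E} under a decay condition, which was removed in \cite{LZ, CSF, O1}.

\begin{theorem}[\cite{E, LZ, CSF, O1}]\label{T0}
Let $n\geq3$ and let $u\in C^{\infty}(\overline{\mathbb{R}_{+}^{n}})$ be a positive solution of
\[
\begin{array}{ccc}
-\Delta u=Ku^{(n+2)/(n-2)} & \text{in} & \mathbb{R}_{+}^{n},\\
\frac{\partial u}{\partial\nu}=cu^{n/(n-2)} & \text{on} & \partial\mathbb{R}_{+}^{n},
\end{array}
\]
where either $K>0$, or $K=0$ and $c>0$. Then $u^{-2/(n-2)}=s|x-z|^{2}+t$ for some $s>0$, $t\in\mathbb{R}$ and $z\in\mathbb{R}^{n}$.
\end{theorem}

Here and below $\nu$ is the outer unit normal. From now on $n\geq2$, $1<p<n$, $p'=p/(p-1)$ and $\Delta_{p}u=\dv(|\nabla u|^{p-2}\nabla u)$.

Theorem \ref{T0} has been extended in two directions. The first keeps the half-space. Hu \cite{Hu} treated subcritical exponents, and Zhou \cite{Z} classified the finite energy solutions of the trace equation for $\Delta_{p}$ (see also \cite{YZ}). The second allows a convex cone but takes $c=0$. There the finite energy solutions were classified by Lions, Pacella and Tricarico \cite{LPT} for $p=2$, and by Ciraolo, Figalli and Roncoroni \cite{CFR} for all $p$. On $\mathbb{R}^{n}$ the energy assumption was removed for certain $p$ in \cite{CMR, O2}. On convex cones this was done for $p>(n+1)/3$ by Chen, Dai, Gui and Luo; see \cite{HR} for an account and for manifolds with convex boundary. These results leave open the case in which the boundary is not flat and the boundary condition is nonlinear.

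\begin{problem}\label{Q}
Does Theorem \ref{T0} hold on convex cones, for every $1<p<n$?
\end{problem}

The appropriate boundary coefficient is dictated by the sharp trace inequality on a convex cone $\{x_{n}>\varphi(x')\}$ \cite{Zu}. In that inequality the trace is integrated against $dx'$, so the Euler-Lagrange equation has $c=-\langle e_{n},\nu\rangle$. On a symmetric wedge or a circular cone this is a constant. The extremals were recently determined by mass transport in \cite{dOS, ZZZ}, but that method does not reach the other solutions.

We consider, on a convex domain $\Omega\subset\mathbb{R}^{n}$ which need not be smooth, the more general equation
\begin{equation}
\begin{array}{ccc}
-\Delta_{p}u=Ku^{p'q-1} & \text{in} & \Omega,\\
|\nabla u|^{p-2}\frac{\partial u}{\partial\nu}+\langle b+\mu x,\nu\rangle u^{q}=0 & \text{on} & \partial\Omega,
\end{array}
\label{Eq}
\end{equation}
where $K,\mu\in\mathbb{R}$, $b\in\mathbb{R}^{n}$ and $p-1<q\leq\frac{n(p-1)}{n-p}$. A \emph{positive solution} is a positive function $u\in C(\overline{\Omega})$, in $W^{1,p}$ on bounded subsets of $\Omega$, which satisfies (\ref{Eq}) weakly against all test functions in $W^{1,p}(\Omega)$ with bounded support. Nothing is required at infinity. (By Moser iteration, continuity and positivity hold for every nontrivial nonnegative weak solution.) We put
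\[
N=\frac{pq}{q-p+1},\quad\alpha=\frac{N-p}{p},\quad\kappa=\frac{p'K}{N\alpha^{p-1}},\quad\beta=\frac{b}{\alpha^{p-1}},\quad\sigma=\frac{\mu}{\alpha^{p-1}}.
\]
Then $N\geq n$, with equality exactly at the critical exponent $q=\frac{n(p-1)}{n-p}$. Our main result answers Problem \ref{Q}.

\begin{theorem}\label{T1}
Let $\Omega\subset\mathbb{R}^{n}$ be a convex domain and $\mu=0$. Assume that either
\begin{enumerate}
\item[(A)] $K>0$ and $b$ is arbitrary, or
\item[(B)] $K=0$, $b$ is a positive multiple of $e_{n}$, and $\Omega=\{x'\in U,\ x_{n}>\varphi(x')\}$, where $U\subset\mathbb{R}^{n-1}$ is a convex domain and $\varphi$ is convex and Lipschitz.
\end{enumerate}
Then (\ref{Eq}) has a positive solution if and only if $q=\frac{n(p-1)}{n-p}$ and $\Omega$ is a cone. In that case the positive solutions are exactly the functions
\begin{equation}
u(x)=\left[\frac{p'\lambda}{\kappa+|\beta+\lambda(x-x_{0})|^{p'}}\right]^{(n-p)/p},\label{bub}
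\end{equation}
where $\lambda>0$ and $x_{0}$ is a vertex of $\Omega$.
\end{theorem}

After a rotation, every convex cone other than $\mathbb{R}^{n}$ has the form in (B) with $U=\mathbb{R}^{n-1}$. The cases $b=0$ and $\Omega=\mathbb{R}_{+}^{n}$ belong to the two lines of work recalled above, and we claim no priority for them. On a general convex cone with $b\neq0$, the classification is to our knowledge new even for $p=2$ and finite energy. The term $\mu x$ is relevant on bounded domains, where it produces a constant coefficient on the ball.

\begin{theorem}\label{T2}
Let $\Omega$ be a bounded convex domain, $q=\frac{n(p-1)}{n-p}$, and let $K,b,\mu$ be arbitrary. Suppose $u$ is a positive solution of (\ref{Eq}). If $\mu\neq0$, then $u$ is given by (\ref{bub}) with $\lambda=\sigma$ and $x_{0}=0$. If $\mu=0$, then $u^{-p/(n-p)}$ is affine, and it is constant when $b=0$.
\end{theorem}

The proofs use the integral method of Obata in the form of \cite{SZ, CFR, Z}. For $v=u^{-1/\alpha}$, the boundary condition says that
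\[
X=|\nabla v|^{p-2}\nabla v-\beta-\sigma x
\]
is tangent to $\partial\Omega$. A shift by a constant vector is used in the same way for capillary surfaces in a wedge \cite{JWXZ}. We combine a Reilly formula for $X$, weighted by a power of $v$, with an identity of Pohozaev type. Such a combination was used for harmonic functions with a nonlinear boundary condition in \cite{GHW}. To avoid assumptions at infinity we evaluate the cutoff function not at $x$, but at a truncation of the point $x-NX/\dv X$. For (\ref{bub}) this point is the vertex $x_{0}$. The cutoff is therefore nearly constant on any bubble which $u$ may contain, and the error it causes there can be absorbed.

Section \ref{sec2} contains the boundary regularity that we need. In Section \ref{sec3} we establish the integral inequality and deduce Theorem \ref{T2}. Theorem \ref{T1} is proved in Section \ref{sec4}, and Section \ref{sec5} is devoted to consequences.

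\section{Regularity up to the boundary\label{sec2}}

We write $A(\xi)=|\xi|^{p-2}\xi$, $\Omega_{R}=\Omega\cap B_{R}$, and $DY=(\partial_{j}Y_{i})$ for a vector field $Y$. Let $H$ be a symmetric matrix, and $S$ a positive definite symmetric matrix whose eigenvalues have ratios at most $\Lambda$. Diagonalizing $S$ gives
\begin{equation}
\tr\left((SH)^{2}\right)\geq\Lambda^{-1}|SH|^{2}.\label{alg}
\end{equation}
This also applies to $SH-tI=S(H-tS^{-1})$. The following form of the Reilly (or Gaffney) inequality is well known; we include the passage to nonsmooth domains.

\begin{proposition}\label{P1}
Let $D$ be a bounded convex domain and $Y\in W^{1,2}(D,\mathbb{R}^{n})$ with $\langle Y,\nu\rangle=0$ on $\partial D$. Then
\[
\int_{D}\tr\left((DY)^{2}\right)\leq\int_{D}(\dv Y)^{2}.
\]
\end{proposition}

\begin{proof}
For smooth $D$ the right side minus the left side is $\int_{\partial D}\Pi(Y,Y)\geq0$, where $\Pi$ is the second fundamental form \cite[Theorem 3.1.1.1]{G}. In general, exhaust $D$ by smooth convex domains $D_{j}$. These have uniform Poincar\'{e}, Sobolev and extension constants. Let $\phi_{j}\in W^{2,2}(D_{j})$ have mean zero and solve
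\[
\Delta\phi_{j}=c_{j},\qquad\frac{\partial\phi_{j}}{\partial\nu}=\langle Y,\nu\rangle,\qquad c_{j}=\frac{1}{|D_{j}|}\int_{D_{j}}\dv Y\rightarrow0.
\]
Extending $\phi_{j}$ to $D$, we find
\[
\int_{D_{j}}|\nabla\phi_{j}|^{2}=\int_{D_{j}}\dv(\phi_{j}Y)=-\int_{D\setminus D_{j}}\dv(\phi_{j}Y)=o(1)\|\nabla\phi_{j}\|_{L^{2}(D_{j})}.
\]
Thus the fields $Y_{j}=Y-\nabla\phi_{j}$ are tangent to $\partial D_{j}$ and converge to $Y$ in $L_{loc}^{2}(D)$. The matrices $DY_{j}$ and $DY$ have the same antisymmetric part $M$, and $\tr((DY)^{2})=|DY|^{2}-2|M|^{2}$. By the smooth case
\[
\int_{D_{j}}|DY_{j}|^{2}\leq\int_{D_{j}}(\dv Y-c_{j})^{2}+2|M|^{2},
\]
and we conclude by lower semicontinuity.
\end{proof}

\begin{proposition}\label{P2}
Let $u$ be a positive solution of (\ref{Eq}) on a convex domain and let $Z=A(\nabla u)+u^{q}(b+\mu x)$. Then for every $R$ we have $\nabla u\in L^{s}(\Omega_{R})$ for all $s<\infty$, and $Z\in W^{1,2}(\Omega_{R})$. Moreover $\langle Z,\nu\rangle=0$ on $\partial\Omega$.
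\end{proposition}

\begin{proof}
We work in a fixed bounded region, and constants may depend on it and on $u$. Two known facts give the integrability of $\nabla u$.

(i) If $B$ is a small ball and $h$ is $p$-harmonic in $\Omega\cap4B$ with zero Neumann data on $\partial\Omega\cap4B$, then
\[
\sup_{\Omega\cap2B}|\nabla h|^{p}\leq\frac{C}{|B|}\int_{\Omega\cap4B}|\nabla h|^{p}.
\]
This is the boundary estimate of \cite{BL} for convex domains, combined with the interior gradient estimate.

(ii) Let $0\leq f\in L_{loc}^{1}(\mathbb{R}^{n})$. Suppose that for each small ball $B$ there are $f_{B},g_{B}\geq0$ with $f\leq f_{B}+g_{B}$ on $2B$ and, for every $\varepsilon>0$,
\[
\int_{2B}f_{B}\leq\varepsilon\int_{4B}f+C_{\varepsilon}|B|,\qquad\sup_{2B}g_{B}\leq\frac{C}{|B|}\int_{4B}f.
\]
Then $f\in L_{loc}^{s}$ for all $s<\infty$. This is the Caffarelli-Peral lemma, in the form of \cite[Theorem 4.2.3]{Sh} applied to $\sqrt{f}$.

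Given a small ball $B$, let $h$ minimize $\int_{\Omega\cap4B}|\nabla h|^{p}$ among the functions equal to $u$ on $\Omega\setminus4B$. Test the equations of $u$ and $h$ with $u-h$. As $u$ is locally bounded, the trace and Poincar\'{e} inequalities in $W^{1,1}$ give
\[
\int_{\Omega}\langle A(\nabla u)-A(\nabla h),\nabla(u-h)\rangle\leq C\int_{\Omega}|u-h|+C\int_{\partial\Omega}|u-h|\leq C\int_{\Omega}|\nabla(u-h)|.
\]
Since $|\xi-\xi'|^{p}\leq\varepsilon|\xi|^{p}+C_{\varepsilon}\langle A(\xi)-A(\xi'),\xi-\xi'\rangle$, Young's inequality yields
\[
\int_{\Omega}|\nabla(u-h)|^{p}\leq2\varepsilon\int_{\Omega\cap4B}|\nabla u|^{p}+C_{\varepsilon}|B|.
\]
By (i) and the minimality of $h$, we can apply (ii) to $f=|\nabla u|^{p}\mathbf{1}_{\Omega}$. This proves the first assertion.

For the second we approximate as in \cite{CM, CFR}. We may take $R$ large. Let $D=\Omega_{4R}$ and choose $\chi\in C_{c}^{\infty}(B_{4R})$ with $\chi=1$ on $B_{3R}$. Set $G=\chi Z-A(\nabla u)$ and $F=\dv(\chi Z)$. Both lie in every $L^{s}(D)$, and on $\Omega_{3R}$ we have $G=u^{q}(b+\mu x)\in W^{1,2}$. By (\ref{Eq}) and the divergence theorem,
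\begin{equation}
\int_{D}\langle A(\nabla u)+G,\nabla\zeta\rangle+F\zeta=0\qquad\text{for all }\zeta\in W^{1,p}(D).\label{weak}
\end{equation}
So $\int_{D}F=0$, and $u$ minimizes $J(f)=\int_{D}\frac{1}{p}|\nabla f|^{p}+\langle G,\nabla f\rangle+Ff$.

Exhaust $D$ by smooth convex domains $D_{j}\Subset D$. Let $G_{j},F_{j}$ be mollifications of $G,F$ on $D_{j}$, with $F_{j}$ corrected by a constant to have mean zero. Let $u_{j}$ be the mean zero minimizer of
\[
J_{j}(f)=\int_{D_{j}}\frac{1}{p}\left(j^{-2}+|\nabla f|^{2}\right)^{p/2}+\langle G_{j},\nabla f\rangle+F_{j}f.
\]
It is smooth on $\overline{D_{j}}$ by \cite{L} and Schauder theory. Extended by zero, $u_{j}$ and $\nabla u_{j}$ are bounded in $L^{p}(D)$. Any weak limit $\overline{u}$ satisfies
\[
J(\overline{u})\leq\liminf J_{j}(u_{j})\leq\limsup J_{j}(u_{j})\leq\lim J_{j}(u)=J(u).
\]
By strict convexity $\nabla\overline{u}=\nabla u$. The $L^{p}$ norms of the gradients then converge, so $\nabla u_{j}\rightarrow\nabla u$ in $L^{p}$. Consequently
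\[
Z_{j}:=\left(j^{-2}+|\nabla u_{j}|^{2}\right)^{(p-2)/2}\nabla u_{j}+G_{j}\rightarrow\chi Z\quad\text{in }L^{p'}.
\]

The field $Z_{j}$ is tangent to $\partial D_{j}$ and $\dv Z_{j}=F_{j}$. The matrix $D(Z_{j}-G_{j})$ satisfies (\ref{alg}) with $\Lambda=\max\{p-1,\frac{1}{p-1}\}$. Take $0\leq\zeta\in C_{c}^{\infty}(B_{2R})$ with $\zeta=1$ on $B_{R}$, and put $k=n+2$, $s=2+\frac{2}{n}$. Proposition \ref{P1} for $\zeta^{k}Z_{j}$, together with (\ref{alg}) and H\"{o}lder's inequality, gives
\[
\int_{D_{j}}|D(\zeta^{k}Z_{j})|^{2}\leq C+C\int_{D_{j}}\zeta^{2k-2}|Z_{j}|^{2}\leq C+C\|\zeta^{k}Z_{j}\|_{L^{s}}^{2-2/k}\|Z_{j}\|_{L^{1}}^{2/k}.
\]
By the Sobolev inequality, $\zeta^{k}Z_{j}$ is bounded in $W^{1,2}(D_{j})$. Hence $Z\in W^{1,2}(\Omega_{R})$, and $\langle Z,\nu\rangle=0$ follows from (\ref{weak}).
\end{proof}

\section{An integral inequality\label{sec3}}

In this section $u$ is a positive solution of (\ref{Eq}) on a convex domain, and either $\mu=0$ or $N=n$. Write $u=v^{-\alpha}$ and define
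\[
X=A(\nabla v)-\beta-\sigma x,\qquad P=\frac{|\nabla v|^{p}+\kappa}{p'v}-\sigma,\qquad E=DX-PI.
\]
Since $(\alpha+1)(p-1)=\alpha q=N/p'$, we have $Z=-\alpha^{p-1}v^{-N/p'}X$. By Proposition \ref{P2}, on each $\Omega_{R}$ the field $X$ is in $W^{1,2}$, while $X$, $P$ and $\nabla v$ are in every $L^{s}$. Equation (\ref{Eq}) becomes
\begin{equation}
\begin{array}{ccc}
\dv X=NP & \text{in} & \Omega,\\
\langle X,\nu\rangle=0 & \text{on} & \partial\Omega.
\end{array}
\label{eqX}
\end{equation}
As $|\nabla v|^{p}=|A(\nabla v)|^{p'}$, the chain rule gives $\partial_{j}|\nabla v|^{p}=p'v_{i}(\partial_{j}X_{i}+\sigma\delta_{ij})$. Therefore $P\in W^{1,s}(\Omega_{R})$ for $s<2$, and
\begin{equation}
\partial_{j}P=v^{-1}v_{i}E_{ij}.\label{dP}
\end{equation}
Set
\[
Q=\tr\left((DX)^{2}\right)-NP^{2}=\tr(E^{2})+(N-n)P^{2}.
\]
Inside $\Omega$ the function $v$ is $C^{1}$, and it is smooth where $\nabla v\neq0$. At such points (\ref{alg}) applies to $E$. Almost everywhere on $\{\nabla v=0\}$ the matrix $E$ is a multiple of $I$. Hence
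\begin{equation}
Q\geq c_{p}|E|^{2}+(N-n)P^{2}\quad\text{a.e.},\label{pos}
\end{equation}
with $c_{p}>0$ depending only on $p$.

\begin{proposition}\label{P3}
Let $\eta\in W^{1,2}(\Omega)$ have bounded support, with $0\leq\eta\leq1$ and $|X||\nabla\eta|\in L^{2}(\Omega)$. Then
\[
\int_{\Omega}\eta^{2}v^{1-N}Q\leq\frac{4}{c_{p}}\int_{\Omega}v^{1-N}|X|^{2}|\nabla\eta|^{2}.
\]
\end{proposition}

\begin{proof}
Let $w=\eta^{2}v^{1-N}$ and $Y=\eta v^{(1-N)/2}X$. Then $Y\in W^{1,2}(\Omega)$ has bounded support and is tangent to $\partial\Omega$. We compute
\[
(\dv Y)^{2}-\tr\left((DY)^{2}\right)=w\left[N^{2}P^{2}-\tr\left((DX)^{2}\right)\right]+\langle\nabla w,(N-1)PX-EX\rangle.
\]
Proposition \ref{P1} on a large $\Omega_{R}$ gives
\[
\int_{\Omega}wQ\leq\int_{\Omega}(N-1)\left[NwP^{2}+P\langle\nabla w,X\rangle\right]-\langle\nabla w,EX\rangle.
\]
On the other hand $\int_{\Omega}\dv(wPX)=0$ by (\ref{eqX}). In view of (\ref{dP}) this reads
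\[
\int_{\Omega}NwP^{2}+P\langle\nabla w,X\rangle=-\int_{\Omega}wv^{-1}\langle\nabla v,EX\rangle.
\]
Combining the two, we obtain
\[
\int_{\Omega}wQ\leq-\int_{\Omega}\langle\nabla w+(N-1)wv^{-1}\nabla v,EX\rangle=-2\int_{\Omega}\eta v^{1-N}\langle\nabla\eta,EX\rangle.
\]
The Cauchy-Schwarz inequality and (\ref{pos}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Taking $\eta=1$ gives $E=0$. By (\ref{dP}) $P$ is constant, and integrating (\ref{eqX}) shows that $P=0$. So $X$ is a constant vector tangent to the boundary of a bounded domain, and thus $X=0$. This means
\[
A(\nabla v)=\beta+\sigma x,\qquad p'\sigma v=\kappa+|\beta+\sigma x|^{p'}.
\]
The second identity gives the assertion for $\mu\neq0$, and the first gives it for $\mu=0$.
\end{proof}

\section{The proof of Theorem \ref{T1}\label{sec4}}

In this section $\mu=0$, one of (A) and (B) holds, and $u$ is a positive solution. In particular $P\geq0$. We start with two pointwise bounds.

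\begin{proposition}\label{P4}
We have $v\leq C(1+|x|)^{p'}$ on $\Omega$.
\end{proposition}

\begin{proof}
After a translation $B_{2r}\subset\Omega$ for some $r>0$, so that $\langle x,\nu\rangle\geq r$ on $\partial\Omega$. The function $f=\varepsilon|x|^{-(N-p)/(p-1)}$ satisfies
\[
A(\nabla f)=-c\varepsilon^{p-1}|x|^{-N}x,\qquad\Delta_{p}f\geq0,\qquad f^{q}=\varepsilon^{q}|x|^{-N},
\]
with $c=c(N,p)>0$. Since $q>p-1$, for small $\varepsilon$ we have $f\leq u$ on $\partial B_{r}$ and $\langle A(\nabla f),\nu\rangle\leq-|b|f^{q}$ on $\partial\Omega$. For $\tau>0$ let $\zeta=(f-\tau-u)_{+}$ on $\Omega\setminus B_{r}$ and $\zeta=0$ on $B_{r}$. It has bounded support, and as $K\geq0$,
\[
\int_{\Omega}\langle A(\nabla f)-A(\nabla u),\nabla\zeta\rangle\leq|b|\int_{\partial\Omega}(u^{q}-f^{q})\zeta\leq0.
\]
Hence $\zeta=0$. Letting $\tau\rightarrow0$ gives $u\geq f$ outside $B_{r}$, which is the claim.
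\end{proof}

\begin{proposition}\label{P5}
In case (B) there is a constant $C_{1}$ such that, for all $x\in\Omega$ and $\varphi(x')\leq t\leq x_{n}$,
\[
v(x',t)\leq C_{1}v(x),\qquad x_{n}-\varphi(x')\leq C_{1}v(x).
\]
\end{proposition}

\begin{proof}
Translations and the scalings $u\mapsto\lambda^{\alpha}u(\lambda\,\cdot)$ preserve the equation, the Lipschitz constant $L$ of $\varphi$, and both assertions. So we may assume $x=e_{n}$ and $\varphi(0)=0$, provided the constants depend only on $n,p,q,b,L$.

On the convex set $\overline{\Omega}$, Lebesgue measure is doubling and balls support a Poincar\'{e} inequality, with constants depending only on $n$. Therefore positive solutions of the homogeneous Neumann problem for $\Delta_{p}$ satisfy the Harnack inequality up to the boundary, and positive supersolutions satisfy the weak Harnack inequality, with constants depending only on $n$ and $p$ \cite[Chapter 8]{BB}. Now $u$ is a supersolution everywhere. It is a solution in the ball of radius $r=(1+L^{2})^{-1/2}$ about $x$, since this ball misses the graph of $\varphi$. It follows that
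\[
u\geq cu(x)\quad\text{on }\overline{\Omega}\cap B_{2},
\]
which gives the first assertion.

Take $0\leq\zeta\in C_{c}^{\infty}(B_{2})$ with $\zeta=1$ on $B_{1}$ and test (\ref{Eq}) with $\zeta^{p}u^{1-p}$. Young's inequality gives
\[
|b|\int_{U}(\zeta^{p}u^{q-p+1})(x',\varphi(x'))\,dx'\leq\int_{\Omega}|\nabla\zeta|^{p}\leq C|U\cap\{|x'|<2\}|.
\]
By convexity $|U\cap\{|x'|<2\}|\leq C|U\cap\{|x'|<r\}|$. Thus $u(x)\leq C$, which is the second assertion.
\end{proof}

We now construct the cutoff function. In case (B) fix $c_{0}>0$ such that $-\langle\beta,\nu\rangle\geq c_{0}$ on the graph of $\varphi$. Let $\theta\in[0,1]$ be a Lipschitz function of $|A(\nabla v)|$ which equals $0$ when $|A(\nabla v)|\leq c_{0}/4$ and $1$ when $|A(\nabla v)|\geq c_{0}/2$. In case (A) let $\theta\equiv1$. For $\ell>0$ define
\[
T=1+|X|,\qquad m=\max\{P,T/\ell\},\qquad y=x-\theta\frac{X}{m},
\]
and let $\mathcal{G}=\{\theta=1,\ P\geq T/\ell\}$. Clearly $|y-x|\leq\ell$.

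\begin{proposition}\label{P6}
There is a constant $C$, independent of $\ell$, such that almost everywhere
\[
T|Dy|\leq C\ell|E|+CT\mathbf{1}_{\Omega\setminus\mathcal{G}}.
\]
\end{proposition}

\begin{proof}
We have $|\nabla v|=|X+\beta|^{p'-1}\leq CT^{p'-1}$. On $\{\theta>0\}$ either $\kappa>0$ or $|X+\beta|\geq c_{0}/4$, so that
\begin{equation}
vP\geq cT^{p'}\quad\text{on }\{\theta>0\}.\label{vP}
\end{equation}
By (\ref{dP}) we get $|\nabla P|\leq CP|E|/T$ on this set. Almost everywhere on $\mathcal{G}$ we have $\nabla\theta=0$ and $\nabla m=\nabla P$, hence
\[
Dy=I-\frac{DX}{P}+\frac{X\otimes\nabla P}{P^{2}}=-\frac{E}{P}+\frac{X\otimes\nabla P}{P^{2}}.
\]
Thus $|Dy|\leq C|E|/P\leq C\ell|E|/T$ on $\mathcal{G}$.

In general $|DX|+|\nabla T|\leq C(|E|+P)$, and so $|\nabla m|\leq Cm(|E|+P)/T$ on $\{\theta>0\}$. Also $|X||\nabla\theta|\leq C|DX|$, because $X$ is bounded where $\nabla\theta\neq0$. Since $0\leq P\leq m$, we conclude that
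\[
|Dy|\leq C+C\frac{|E|+P}{m}\leq C+C\frac{\ell|E|}{T}.\qedhere
\]
\end{proof}

Let
\[
\mathcal{I}(\rho)=\int_{\Omega_{\rho}}v^{1-N}Q,
\]
which is finite by Proposition \ref{P2}. Fix $1\leq R\leq\rho<\rho+h\leq2R$ and take $\ell=\delta h$, with $0<\delta\leq1/4$ to be chosen. The constants $C$ below do not depend on $R,\rho,h,\delta$.

Choose a smooth function $0\leq\psi\leq1$ on $\mathbb{R}^{n}$, equal to $1$ on $B_{\rho+h/4}$ and supported in $B_{\rho+h/2}$, with $|\nabla\psi|\leq8/h$. Then $\eta=\psi\circ y$ equals $1$ on $\Omega_{\rho}$ and vanishes outside $\Omega_{\rho+3h/4}$. By Proposition \ref{P6} it is admissible in Proposition \ref{P3}, and with (\ref{pos}) we obtain
\begin{equation}
\mathcal{I}(\rho)\leq C\delta^{2}\mathcal{I}(\rho+h)+\frac{C}{h^{2}}\int_{\mathcal{B}}v^{1-N}T^{2},\qquad\mathcal{B}=\Omega_{\rho+3h/4}\setminus\mathcal{G}.\label{main}
\end{equation}
We split $\mathcal{B}$ into $\mathcal{B}_{2}=\mathcal{B}\cap\{\theta<1,\ v<\ell\}$ and $\mathcal{B}_{1}=\mathcal{B}\setminus\mathcal{B}_{2}$.

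On $\mathcal{B}_{1}$ we have
\[
1\leq T\leq C(v/\ell)^{p-1}.
\]
Indeed, where $\theta=1$ this follows from $P<T/\ell$ and (\ref{vP}), and where $\theta<1$ we have $T\leq C$ and $v\geq\ell$. Together with Proposition \ref{P4} this gives $c\leq v/\ell\leq CR^{p'}/\ell$ on $\mathcal{B}_{1}$. Let $\gamma=\max\{2p-1-N,0\}$. Then $v^{1-N}T^{2}\leq C\ell^{1-N}(v/\ell)^{2p-1-N}\leq C\ell^{1-N}(R^{p'}/\ell)^{\gamma}$, and so
\begin{equation}
\frac{1}{h^{2}}\int_{\mathcal{B}_{1}}v^{1-N}T^{2}\leq C_{\delta}R^{n+p'\gamma}h^{-k},\qquad k=N+1+\gamma.\label{B1}
\end{equation}

The set $\mathcal{B}_{2}$ is empty in case (A). In case (B) let $x\in\mathcal{B}_{2}$, and let $\nu$ be the normal at $(x',\varphi(x'))$. For almost every $x'$, the function $t\mapsto\langle X(x',t),\nu\rangle$ is absolutely continuous and vanishes at $t=\varphi(x')$. Its derivative is $P\langle e_{n},\nu\rangle+\langle Ee_{n},\nu\rangle\leq|E|$. Therefore
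\[
\frac{c_{0}}{2}\leq\langle A(\nabla v(x))-\beta,\nu\rangle\leq\int_{\varphi(x')}^{x_{n}}|E|(x',t)\,dt.
\]
By Proposition \ref{P5}, $x_{n}-\varphi(x')\leq C_{1}\ell$ and
\[
v^{1-N}(x)\leq C\ell\int_{\varphi(x')}^{x_{n}}\left(v^{1-N}|E|^{2}\right)(x',t)\,dt.
\]
If $C_{1}\delta\leq1/4$, the segment of integration lies in $B_{\rho+h}$. We integrate in $x_{n}$, over a set of length at most $C_{1}\ell$, and then in $x'$. As $T\leq C$ on $\mathcal{B}_{2}$, the result is
\begin{equation}
\frac{1}{h^{2}}\int_{\mathcal{B}_{2}}v^{1-N}T^{2}\leq C\delta^{2}\mathcal{I}(\rho+h).\label{B2}
\end{equation}

By (\ref{main}), (\ref{B1}) and (\ref{B2}), we can fix $\delta$ so that
\[
\mathcal{I}(\rho)\leq\frac{1}{2}\mathcal{I}(\rho+h)+CR^{n+p'\gamma}h^{-k}.
\]
Iterate this along the radii $(2-\tau^{i})R$, $i\geq0$, where $0<\tau<1$ and $2\tau^{k}>1$. Since $\mathcal{I}(2R)<\infty$, we get
\[
\mathcal{I}(R)\leq CR^{n+p'\gamma-k}=CR^{\,n-N-1+\gamma/(p-1)}.
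\]
The exponent is negative, because $N\geq n$ and $N>p$ implies $\gamma<p-1$. Letting $R\rightarrow\infty$ shows that $Q=0$.

By (\ref{pos}) and (\ref{dP}), $E=0$ and $P$ is a constant $\lambda\geq0$ with $(N-n)\lambda=0$. In case (A), $\lambda>0$ since $\kappa>0$. In case (B), $\lambda=0$ would give $\nabla v=0$ and $X=-\beta$, which is not tangent to the graph. So $\lambda>0$ and $N=n$.

From $DX=\lambda I$ we get $X=\lambda(x-x_{0})$ for some $x_{0}$. Then $\langle x-x_{0},\nu\rangle=0$ a.e. on $\partial\Omega$, that is, $\langle x-x_{0},\nabla\mathbf{1}_{\Omega}\rangle=0$ as a distribution. Hence $\Omega$ is a cone with vertex $x_{0}$. Finally, $P=\lambda$ says that
\[
p'\lambda v=\kappa+|\beta+\lambda(x-x_{0})|^{p'},
\]
which is (\ref{bub}).

Conversely, let $\Omega$ be a cone with vertex $x_{0}$ and define $v$ by this formula. It is positive on $\overline{\Omega}$: in case (A) because $\kappa>0$, and in case (B) because $x_{0}-te_{n}\notin\overline{\Omega}$ for $t>0$. It has $X=\lambda(x-x_{0})$ and $P=\lambda$, so (\ref{eqX}) holds with $N=n$. Theorem \ref{T1} is proved.

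\section{Consequences and remarks\label{sec5}}

Theorem \ref{T1} covers constant boundary coefficients on the local models of a manifold with corners, for all angles less than $\pi$.

\begin{corollary}\label{C1}
Let $\nu_{1},\dots,\nu_{k}$ be linearly independent unit vectors and $\Omega=\bigcap_{i}\{\langle x,\nu_{i}\rangle<0\}$. Consider
\[
\begin{array}{ccl}
-\Delta_{p}u=Ku^{p'q-1} & \text{in} & \Omega,\\
|\nabla u|^{p-2}\frac{\partial u}{\partial\nu}=c_{i}u^{q} & \text{on} & \text{the face with normal }\nu_{i}.
\end{array}
\]
Assume that $K>0$, or that $K=0$ and the constants $c_{i}$ are nonnegative and not all zero. If $p-1<q<\frac{n(p-1)}{n-p}$, there is no positive solution. If $q=\frac{n(p-1)}{n-p}$, the positive solutions are given by (\ref{bub}), where $b$ is any vector with $\langle b,\nu_{i}\rangle=-c_{i}$.
\end{corollary}

\begin{proof}
Such a vector $b$ exists by linear independence. If $K=0$, rotate so that $b$ points along $e_{n}$. The faces with $c_{i}=0$ then define $U$, and the others define $\varphi$.
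\end{proof}

The same statement holds on the circular cone $\{x_{n}>L|x'|\}$, $L\geq0$, with a constant coefficient $c$. One takes $b=c\sqrt{1+L^{2}}\,e_{n}$.

When $p=2<n$ and $q$ is critical, Corollary \ref{C1} is a theorem of Obata type. Consider a metric $u^{4/(n-2)}|dx|^{2}$ on a convex corner, with $u$ in our regularity class. If it has constant positive scalar curvature, and each face has constant mean curvature, then it has constant sectional curvature.

We next return to the trace inequality. Let $\varphi$ be convex and positively homogeneous of degree one on $\mathbb{R}^{n-1}$. Put $\Omega=\{x_{n}>\varphi(x')\}$ and $p_{\ast}=\frac{p(n-1)}{n-p}$. A positive critical point of
\[
\mathcal{S}(u)=\frac{\int_{\Omega}|\nabla u|^{p}}{\left(\int_{\mathbb{R}^{n-1}}|u(x',\varphi(x'))|^{p_{\ast}}dx'\right)^{p/p_{\ast}}}
\]
has a multiple which solves (\ref{Eq}) with $K=\mu=0$, $b=e_{n}$ and $q=p_{\ast}-1$. The function $|x+e_{n}|^{-(n-p)/(p-1)}$ minimizes $\mathcal{S}$ by \cite{Zu}. Since $\mathcal{S}$ is invariant under dilations and under translations along the set of vertices, Theorem \ref{T1} gives the following.

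\begin{corollary}
Every positive critical point of $\mathcal{S}$ is a minimizer. It equals $C|x-x_{0}+te_{n}|^{-(n-p)/(p-1)}$ for some $C,t>0$ and some vertex $x_{0}$.
\end{corollary}

On the unit ball $\langle x,\nu\rangle=1$, so Theorem \ref{T2} applies to a constant coefficient of either sign.

\begin{corollary}
Let $K,c\in\mathbb{R}$ and $p^{\ast}=\frac{np}{n-p}$. Every positive solution of
\[
\begin{array}{ccc}
-\Delta_{p}u=Ku^{p^{\ast}-1} & \text{in} & \mathbb{B}^{n},\\
|\nabla u|^{p-2}\frac{\partial u}{\partial\nu}=cu^{p_{\ast}-1} & \text{on} & \partial\mathbb{B}^{n},
\end{array}
\]
is a multiple of $(1+t|x|^{p'})^{-(n-p)/p}$ for some $t>-1$. If $c\neq0$ there is at most one.
\end{corollary}

\begin{remark}
The sign of $b$ matters in (B): on the half-space, $u=1+x_{n}$ solves (\ref{Eq}) with $K=\mu=0$ and $b=-e_{n}$. Convexity cannot be dropped either, as nonradial solutions with $b=0$ exist on some nonconvex cones \cite{CPP}. Our argument does not treat $K<0$ on unbounded domains, nor boundary coefficients which are not of the form in (\ref{Eq}).
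\end{remark}

\end{document}
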